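\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bld}{\operatorname{bld}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\tp}{\mathrm{top}}

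\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{conj}{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}

\title{The optimal bound for building\\ log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

Let $x$ be a Kawamata log terminal point of a projective log variety of
dimension $n$, with minimal log discrepancy $a$. Let $H$ be an ample
$\Q$-divisor of degree at least $1$ on every subvariety through $x$.
Ambro conjectured that a divisor $D\sim_\Q cH$ can make $x$ a log canonical
center as soon as $c>a$. We show that this is false in every dimension
$n\ge 2$, and that the correct threshold is $n^{1-1/n}a^{1/n}$.
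\par
The bound remains true with the log canonical threshold of the maximal ideal
in place of $a$, and it is sharp for each of the quotient singularities
$\frac1r(1,\ldots,1)$. As an application, we obtain a sharp form of Fujita's
freeness statement which improves as the singularity gets worse.

\tableofcontents

\section*{Introduction}

A section of an adjoint line bundle that does not vanish at a given point is
usually obtained from a divisor which makes this point a log canonical
center. The smaller the degree of the divisor, the better the result.
Let $(X,B)$ be a projective log variety of dimension $n$, let $x$ be a closed
point at which it is Kawamata log terminal, and let $H$ be an ample
$\Q$-Cartier divisor. Following F. Ambro \cite[Chapter 5]{Am}, set
$$
\bld_x(B;H)=\inf\{c>0;\ a(x;X,B+D)=0
\mbox{ for some effective } D\sim_\Q cH\},
$$
where $a(x;X,B)$ denotes the minimal log discrepancy. We write $\lct_x(X,B)$
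for the log canonical threshold of the maximal ideal $\fm_x$. It is at most
$a(x;X,B)$, and at most $n$ by \cite[18.22]{Ko1}. Here are three examples.

\begin{itemize}
\item[(1)] If $X$ is a curve, then $\bld_x(B;H)=a(x;X,B)/\deg H$.
\item[(2)] If $H$ is a hyperplane in $\bP^n$, then $\bld_x(0;H)=n$.
\item[(3)] If $H$ is very ample, then general hyperplane sections through
$x$ give $\bld_x(B;H)\le\lct_x(X,B)$.
\end{itemize}

The divisor $H$ is called {\em normalized at $x$} if $H^{\dim W}\cdot W\ge 1$
for every subvariety $x\in W\subseteq X$. Under this numerical assumption one
has the quadratic bound
$$
\bld_x(B;H)<\tfrac12 n(n+1)\qquad (n\ge 2),
$$
which goes back to U. Angehrn and Y.-T. Siu \cite{AS} and to J. Koll\'ar
\cite{Ko2}, and which is deduced from adjunction in \cite[Theorem 5.6]{Am}.
The examples suggest that the dimension should give way to an invariant of
the singularity.

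\begin{conj}\label{ambro}\cite[Conjecture 7]{Am}
If $H$ is normalized at $x$, then $\bld_x(B;H)\le a(x;X,B)$.
\end{conj}

Most later work concerns the consequence of these bounds for a nonsingular
$X$ and an ample line bundle $L$, namely the freeness of $K_X+mL$. The
quadratic bound for $m$ was lowered by S. Helmke \cite{Hel}, G. Heier
\cite{Hei}, and L. Ghidelli and J. Lacini \cite{GL}. J. Han obtained a linear
bound \cite{Ha2}, and Fujita's bound $m\ge n+1$ is proved in the recent
preprint \cite{OAI}. These bounds depend on the dimension alone. We
determine how the singularity enters.

\begin{mainthm}\label{A}
Let $(X,B)$ be a complex projective log variety of dimension $n$, with $B$ a
$\Q$-divisor. Let $x\in X\setminus LCS(X,B)$ be a closed point, and let $H$ be
an ample $\Q$-Cartier divisor normalized at $x$. Then
$$
\bld_x(B;H)^n\ \le\ n^{n-1}\lct_x(X,B)\ \le\ n^{n-1}a(x;X,B).
$$
\end{mainthm}

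In particular $\bld_x(B;H)\le n$, and $\bld_x(B;H)$ tends to $0$ with the
minimal log discrepancy. It follows that a Cartier divisor
$L\equiv K_X+B+hH$ is free at $x$ whenever $h^n>n^{n-1}\lct_x(X,B)$
(Corollary~\ref{free}). Fujita's freeness statement is a special case.
Neither the exponent nor the constant can be improved.

\begin{mainthm}\label{B}
Let $n\ge 2$ and $r\ge 1$. There exist a projective variety $X$ of dimension
$n$, nonsingular outside a point $x$ of type $\frac1r(1,\ldots,1)$, and an
ample $\Q$-Cartier divisor $H_0$, with the following properties:
\begin{enumerate}
\item $a(x;X,0)=\lct_x(X,0)=n/r$;
\item for every rational $\lambda\ge r^{1/n}$, the divisor $\lambda H_0$ is
normalized at $x$ and $\bld_x(0;\lambda H_0)=n/\lambda$;
\item $x$ is a base point of a Cartier divisor $\Q$-linearly equivalent to
$K_X+nH_0$.
\end{enumerate}
\end{mainthm}

As $\lambda$ decreases to $r^{1/n}$, the number $n/\lambda$ tends to the bound
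of Theorem~\ref{A}. For $r\ge 2$ and $\lambda<r$ it exceeds $n/r$. Thus
{\em Conjecture~\ref{ambro} is false in every dimension $n\ge 2$}. We do not
decide whether it holds when $H$ is Cartier, nor do we compute the exact
supremum of $\bld_x$ for minimal log discrepancies other than $n/r$.
\par
Chapter $1$ collects the known results that we use. Chapter $2$ is local. It
studies the restriction of the valuation $\xi$ which minimizes the normalized
volume to a ring of invariants $S$. The volume $e$ of this restriction is at
most $1$, and $\ord_F\ge e\,\ord_F(\fm_x)\,\xi$ on $S$ for every divisor $F$
over $x$.
\par
In Chapter $3$ we cut down log canonical centers
$X=Z_0\supset Z_1\supset\cdots\supset\{x\}$. We do not restrict to the
centers by adjunction. Instead we degenerate $X$ along each of them, so that
in the end they all correspond to rings of invariants on a single
singularity. One valuation $\xi$ then measures all the steps at once.
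\par
Chapter $4$ contains the proofs of the two theorems. If the divisor used on
$Z_i$ has value $t_i$ under $\xi$, its degree is essentially at most
$e_i^{1/n}t_i$. Log canonicity gives $\sum t_i\le n$ and
$\sum e_it_i\le\lct_x(X,B)$, and Theorem~\ref{A} follows from H\"older's
inequality.
\par
Several ingredients come from elsewhere. Divisors attached to bases were
introduced in K-stability \cite{FO,BJ}, and the use of bases adapted to two
filtrations is due to Abban and Zhuang \cite{AZ}. Averaging vanishing orders
over a basis in the freeness problem, and estimating the average along a
center by a Brunn--Minkowski argument, are ideas that we associate with the
recent work on Fujita's conjecture \cite{Ha2,OAI}, and we claim no credit for
them. The shape of Theorem~\ref{A} was suggested by Han's local inequality
$\widehat{\vol}(x,X)\le n^{n-1}a(x;X,0)$ \cite{Ha1}, which is an equality for
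the same quotient singularities. No result of \cite{Ha1,Ha2,OAI} is used in
the proofs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Log pairs and valuations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Prerequisites}

We work over $\C$. A {\em log variety} $(X,B)$ is a normal variety with an
effective $\Q$-divisor such that $K_X+B$ is $\Q$-Cartier. The log discrepancy
of a prime divisor $E$ over $X$, or of a valuation $w$, is written $a(E;B)$,
or $a(w;B)$. We abbreviate log canonical, Kawamata log terminal and purely log
terminal by lc, klt and plt. The multiplier ideal is $\cI(X,B)$, and its zero
locus $LCS(X,B)$ is the set where the pair is not klt. Note that
$$
\lct_x(X,B)=\inf_F\frac{a(F;B)}{\ord_F(\fm_x)},
$$
where $F$ runs over the prime divisors with center $x$.
\par
Let $(X,B)$ be klt and let $D$ be an effective $\Q$-Cartier divisor. The
following facts are standard.

\begin{itemize}
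\item[(F1)] \cite{Ka} If $(X,B+D)$ is lc at $x$, it has a minimal lc center
$Z$ at $x$. We set $Z=X$ if the pair is klt at $x$. A nonzero regular function
$g$ vanishes on $Z$ if and only if $(X,B+D+\epsilon\dv g)$ fails to be lc at
$x$ for every $\epsilon>0$.

\item[(F2)] (Tie breaking, \cite{Ka}, \cite[8.7.1]{Ko3}) If moreover
$Z\ne X$, then near $x$ there is an effective $\Q$-Cartier divisor $D^*$, a
small perturbation of $D$, such that $(X,B+D^*)$ is lc with exactly one lc
place $E$. This $E$ has center $Z$, and $a(E;B+D)=0$.

\item[(F3)] (Inversion of adjunction, \cite[17.6, 17.7]{Ko1}) Let
$(\cX,\cB+X')$ be plt, with $X'$ a prime Cartier divisor, and set
$B'=\cB|_{X'}$. Then $(X',B')$ is klt. For an effective $\Q$-Cartier divisor
$\Delta$ not containing $X'$, the pair $(\cX,\cB+X'+\Delta)$ is lc at a point
of $X'$ if and only if $(X',B'+\Delta|_{X'})$ is. The same holds for a power
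of an ideal in place of $\Delta$.

\item[(F4)] (Restriction, \cite[9.5.13]{La}) In the setting of (F3),
$\cI(X',B'+\Delta|_{X'})\subseteq\cI(\cX,\cB+\Delta)\cdot\cO_{X'}$.

\item[(F5)] (Semicontinuity, \cite[Sections 7, 8]{Ko2}) Let $D$ and $D'$ be
combinations, with fixed nonnegative coefficients, of effective Cartier
divisors moving in an algebraic family. The set of pairs $(y,D)$ with
$y\in LCS(X,B+D)$ is closed. If all the pairs $(X,B+D)$ are lc at $x$, the lc
threshold at $x$ of $D'$ with respect to $(X,B+D)$ takes finitely many values.
\end{itemize}

Facts (F4) and (F5) hold for real coefficients as well.

\subsection{Bases}

Let $w$ be a valuation which is nonnegative on a domain $R$. We write
$\gr_wR$ for the associated graded ring, and $\ini(s)$ for the initial form of
$s\ne 0$. A basis of a finite dimensional subspace $V\subset R$ is
{\em adapted to $w$} if its initial forms are linearly independent. The
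adapted bases are exactly those which maximize $\sum_s w(s)$, and we denote
the maximum by $w(\det V)$. More generally, a basis is adapted to a filtration
of $V$ if each step of the filtration is spanned by a part of the basis. Any
two filtrations have a common adapted basis.

\subsection{The minimizer of the normalized volume}

The next statement summarizes work of Li, Blum, Xu, Li--Xu and Xu--Zhuang
\cite{Li,Bl,Xu,LX,XZ1,XZ2}. Part $2$ is the Stable Degeneration Theorem
\cite[Theorem 1.2]{XZ2}, together with \cite{LX}. Part $3$ is the
K-semistability of the minimizer, proved in \cite[Section 3]{XZ1}.

\begin{thm}\label{sd}
Let $(X=\Spec R,B)$ be klt of dimension $n$, and let $x$ be a closed point.
Among the valuations centered at $x$ with log discrepancy $n$ there is a
unique one of smallest volume, called the {\em minimizer} and denoted $\xi$.
\begin{enumerate}
\item The valuation ideals of $\xi$ and the powers of $\fm_x$ are linearly
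bounded by each other.
\item The ring $\gr_\xi R$ is finitely generated, and $(X,B)$ degenerates to a
klt log variety $(\Spec\gr_\xi R,\bar B)$ of dimension $n$, with $\bar B$
homogeneous. The minimizer at its vertex is the valuation given by the lowest
weight.
\item Set $\Xi_k=\sum_{c\le k}c\dim(\gr_\xi R)_c$. For every prime divisor $F$
with center $x$,
$$
\lim_{k\to\infty}\frac{n}{\Xi_k}\sum_{b\ge 1}
\dim\operatorname{Im}\big(\{\ord_F\ge b\}\to R/\{\xi\ge k\}\big)\le a(F;B).
$$
\end{enumerate}
\end{thm}

By uniqueness, $\xi$ is invariant under any torus which preserves $B$ and
fixes $x$. Its valuation ideals are then graded.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Faces of semistable cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Vanishing along a general fiber}

Let $\pi:Y\to Y_0$ be a dominant morphism of affine varieties of dimensions
$p+q$ and $p\ge 1$. Let $1\in A_0\subseteq A_1\subseteq\cdots$ be subspaces of
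$\cO(Y)$ such that
$$
\textstyle\bigcup_iA_i=\cO(Y),\qquad A_iA_j\subseteq A_{i+j},\qquad
\dim A_i=O(i^{p+q}).
$$
Set $A_i^0=A_i\cap\cO(Y_0)$. Let $y\in Y$ be a point such that $\pi$ is smooth
at $y$ and $Y_0$ is nonsingular at $\pi(y)$. Let $w$ be the order of vanishing
along the component through $y$ of the fiber of $\pi$. For $q=0$, the second
part of the next lemma is the estimate behind the volume bound of \cite{Fu}.

\begin{lem}\label{bm}
The limit $\sigma=\lim p!\,\dim A^0_i/i^p$ exists and is positive. Moreover:
\begin{enumerate}
\item there is a constant $C$ such that $w\le Ci$ on $A_i\setminus 0$ for all
$i$;
\item $\displaystyle\lim_{i\to\infty}\frac{w(\det A_i)}{i\dim A_i}\ge
\frac{p}{p+q+1}\,\sigma^{1/p}$;
\item for any $C$ as in $1$, we have
$\dim A^0_i\le\sigma i^p/p!+(Ci+1)^p-(Ci)^p$ for all $i\ge 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose local coordinates $u_1,\ldots,u_p\in\cO(Y_0)$ and
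$u'_1,\ldots,u'_q\in\cO(Y)$ at $y$. Order the exponents
$(\alpha,\alpha')\in\N^p\times\N^q$ first by $|\alpha|=\sum\alpha_j$, and then
lexicographically. Let $\nu(s)$ be the smallest exponent in the Taylor series
of $s$. Then $w(s)=|\alpha|$ if $\nu(s)=(\alpha,\alpha')$, and
$\nu(A_i\setminus 0)$ has $\dim A_i$ elements.
\par
The graded semigroup formed by the sets $\nu(A_i\setminus 0)$ generates
$\Z^{p+q+1}$, since $A_i$ contains $1$ and the coordinates for large $i$. By
the theory of Newton--Okounkov bodies \cite{KK,LM}, the sets
$\frac1i\nu(A_i\setminus 0)$ lie in a closed convex set
$\Delta\subset\R_{\ge 0}^{p+q}$ with nonempty interior, and equidistribute in
it with density $i^{p+q}$. The growth condition makes $\Delta$ bounded, which
gives $1$. In the same way the spaces $A^0_i$ give a convex body
$\Delta_0\subset\R^p$ of volume $\sigma/p!$, with
$\Delta_0\times 0\subseteq\Delta$.
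\par
The limit in $2$ is the mean of $|\alpha|$ over $\Delta$. Let $\Pi\ni 0$ be
the projection of $\Delta$ to $\R^q$, and write the volume of the slice over
$\alpha'\in\Pi$ as $\rho(\alpha')^p/p!$. Among the subsets of $\R_{\ge 0}^p$
of this volume, the simplex $|\alpha|\le\rho$ has the smallest mean of
$|\alpha|$, namely $\frac p{p+1}\rho$. So the limit is at least
$$
\frac{p}{p+1}\cdot\frac{\int_\Pi\rho^{p+1}}{\int_\Pi\rho^p}.
$$
By Brunn--Minkowski $\rho$ is concave, and $\rho(0)\ge\sigma^{1/p}$. Hence for
$0<t\le 1$,
$$
\int_\Pi\rho^{p+1}\ge\int_{t\Pi}\rho^{p+1}\ge
t^q\int_\Pi\big(t\rho+(1-t)\sigma^{1/p}\big)^{p+1}.
$$
Equality holds at $t=1$, so the derivative of the right side at $t=1$ is
nonnegative. This says that
$(p+q+1)\int\rho^{p+1}\ge(p+1)\sigma^{1/p}\int\rho^p$, and $2$ follows.
\par
Finally, $\dim A_i^0$ is at most the number of lattice points in $i\Delta_0$,
hence at most $\vol(i\Delta_0+[0,1]^p)$. By monotonicity of mixed volumes,
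$\vol(K+[0,1]^p)-\vol(K)$ increases with the convex body $K$. Since
$i\Delta_0\subseteq[0,Ci]^p$, we obtain $3$.
\end{proof}

\subsection{Divisors of bases on a cone}

\begin{defn}
A {\em semistable cone} is a klt log variety $(X=\Spec R,B)$ with a grading
$R=\bigoplus_{c\ge 0}R_c$ by real weights, such that $R_0=\C$, the divisor $B$
is homogeneous, and the lowest weight valuation $\xi$ is the minimizer at the
vertex $o$.
\end{defn}

Until the end of Section~\ref{small} we fix a semistable cone of dimension
$n\ge 2$. For an interval $I$ we write $R_I=\bigoplus_{c\in I}R_c$. The number
$G_k=\dim R_{\le k}$ is asymptotic to a positive multiple of $k^n$, so
\begin{equation}\label{ck}
c_k:=\frac n{\Xi_k}\sim\frac{n+1}{kG_k}.
\end{equation}
The weights generate a free abelian group $\Lambda\subset\R$ of finite rank.
For every $\eta>0$ there are a surjective homomorphism $\zeta:\Lambda\to\Z$
and a real number $M>0$ such that
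\begin{equation}\label{zeta}
c\le\zeta(c)/M\le(1+\eta)c\qquad\mbox{for every weight }c.
\end{equation}
Indeed, it is enough to arrange this for the weights of finitely many
generators.

\begin{lem}\label{unif}
Let $0<\epsilon<1$. If $k$ is large enough, then for every homogeneous basis
$\{s\}$ of $R_{\le k}$ the pair $(X,B+(1-\epsilon)c_k\sum_s\dv s)$ is klt.
\end{lem}

\begin{proof}
Take $\zeta$ as in (\ref{zeta}), and let $R=\bigoplus_{l\in\N}R^l$ be the
grading that it defines. For a prime divisor $F$ with center $o$, set
$\beta_l=\ord_F(\det R^l)$. A Veronese subring of $\bigoplus R^l$ is the
section ring of an ample line bundle, and $\ord_F$ defines a linearly bounded
multiplicative filtration on it. By \cite[Lemma 2.9, Corollary 2.10]{BJ}, the
limit $\beta=\lim\beta_l/l^n$ exists along the degrees of this subring, and
$\beta_l\le(1+o(1))\beta l^n$ {\em uniformly in $F$}. Multiplication by a
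nonzero element of degree $l'$ shows that $\beta_l\le\beta_{l+l'}$. Such
elements exist in every residue class, so both assertions extend to all
degrees. It also follows that each $\beta_l$ is at most $\beta$ times a
constant independent of $F$. Thus there is $k_0$, independent of $F$ and of
the basis, such that for $k\ge k_0$
$$
\sum_s\ord_F(s)\le\sum_{l\le(1+\eta)Mk}\beta_l\le
(1+\eta)^{n+2}\,\frac{\beta(Mk)^{n+1}}{n+1}.
$$
On the other hand, $\bigoplus_{l<Mk}R^l$ injects into $R/R_{\ge k}$. So
Theorem~\ref{sd}.3 gives
$$
\frac{\beta M^{n+1}}{n+1}\cdot\lim_{k\to\infty}c_kk^{n+1}\le a(F;B).
$$
For $\eta$ small and $k$ large we obtain
$(1-\frac\epsilon2)c_k\sum_s\ord_F(s)\le a(F;B)$ for all $F$. The pair with
coefficient $(1-\frac\epsilon2)c_k$ then has nonnegative minimal log
discrepancy at $o$, so it is lc near $o$. The pair in the statement is
therefore klt near $o$, and everywhere by homogeneity.
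\end{proof}

Let $s^\tp$ be the homogeneous component of highest weight of $s\ne 0$. For
$D=\sum b_i\dv(s_i)$ with real $b_i\ge 0$, set $D^\tp=\sum b_i\dv(s_i^\tp)$.

\begin{lem}\label{top}
If $f\in\cI(X,B+D^\tp)$ is homogeneous and nonzero, there is $h\in\cI(X,B+D)$
with $h^\tp=f$. In particular, $(X,B+D)$ is klt if $(X,B+D^\tp)$ is.
\end{lem}

\begin{proof}
Choose $\zeta$ as in (\ref{zeta}), with $\eta$ so small that $\zeta$ preserves
all strict inequalities between a weight occurring in $f$ or in some $s_i$ and
any other weight. Grade $R[t]$ by $\zeta$ and $\deg t=1$. Homogenizing the
$s_i$, we obtain a homogeneous divisor $\Delta$ on $X\times\A^1$ which
restricts to $D^\tp$ at $t=0$ and to $D$ at $t=1$. By (F4), $f$ lifts to
$\cI(X\times\A^1,B\times\A^1+\Delta)$. This ideal is homogeneous, so we may
take a lift $f+tf_1+t^2f_2+\cdots$ which is homogeneous. Over $t\ne 0$ the
action of $\C^*$ identifies the pair with $(X,B+D)\times\C^*$. Hence
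$h=f+f_1+f_2+\cdots$ lies in $\cI(X,B+D)$. The last assertion is the case
$f=1$.
\end{proof}

\begin{defn}
A {\em face} of $R$ is the degree zero part $S$ of a second grading of $R$ by
$\N$, compatible with the first. If $\dim S=d\ge 1$, its {\em volume} is
$e=\lim d!\,\dim S_{\le k}/k^d$.
\end{defn}

A face is a finitely generated normal graded subring, and it is also a
quotient of $R$. Thus $Z=\Spec S$ is a subvariety of $X$, and there is a
retraction $\pi:X\to Z$.

\begin{prop}\label{count}
The volume $e$ of a face $S$ of dimension $d\ge 1$ satisfies $0<e\le 1$. For
every $\epsilon>0$ there is a constant $C(n,\epsilon)$, independent of the
cone and of the face, such that
$$
\dim S_{\le b}\le(e+\epsilon)\frac{b^d}{d!}+C(n,\epsilon)
\qquad\mbox{for all real } b\ge 0.
$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{bm} to $\pi:X\to Z$ and $A_k=R_{\le k}$, at a general point
$y$. Here $\sigma=e$ and $a(w;B)=d$. Choose a basis of $R_{\le k}$ adapted
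both to $w$ and to the subspaces $R_{\le c}$. Its top components form a
homogeneous basis. Lemmas~\ref{unif} and \ref{top} give
$(1-\epsilon)c_k\,w(\det R_{\le k})<d$ for large $k$. By (\ref{ck}) and
Lemma~\ref{bm}.2 we get $(1-\epsilon)de^{1/d}\le d$. Hence $e\le 1$.
\par
Let $s$ be homogeneous of weight $c>0$. Choose a homogeneous basis of
$R_{\le k}$ adapted to the ideals $(s^j)$. The product of its elements is
divisible by $s$ to the power $\sum_{j\ge 1}G_{k-jc}\sim 1/(c\,c_k)$. By
Lemma~\ref{unif}, $(X,B+b\dv s)$ is klt for all $0\le b<1/c$. By
Lemma~\ref{top}, the same holds for every nonzero $s\in R_{\le k}$ and all
$0\le b<1/k$. Therefore $w\le dk$ on $R_{\le k}\setminus 0$, and
Lemma~\ref{bm}.3 gives
$$
\dim S_{\le k}\le e\frac{k^d}{d!}+(dk+1)^d-(dk)^d\qquad(k=1,2,\ldots).
$$
Since $e\le 1$ and $d\le n$, this implies the second assertion.
\end{proof}

\subsection{Functions of small weight}\label{small}

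\begin{prop}\label{weight}
Let $S$ be a face of dimension $d\ge 1$ and volume $e$. For every closed point
$z\in Z\setminus\{o\}$ there is a homogeneous $f\in S$ of positive weight at
most $1/e$ such that $f(z)\ne 0$.
\end{prop}

\begin{proof}
Let $\lambda$ be the smallest positive weight of a homogeneous element of $R$
that does not vanish at $z$. Since $R$ is the direct sum of $S$ and the ideal
of $Z$, there is $f\in S_\lambda$ with $f(z)=1$. We must show that
$e\lambda\le 1$.
\par
A normal graded domain of dimension one with weight zero part $\C$ is a
polynomial ring. So if $d=1$, then $S=\C[f]$ and $e=1/\lambda$. Assume from
now on that $d\ge 2$ and $e\lambda>1$. We will construct a divisor $D$ such
that $(X,B+D)$ is klt neither at $o$ nor at $z$, while
$f\in\cI(X,B+D^\tp)$.

\medskip
{\it Step 1. The level set.} The integral closure of $\C[f]$ in $R$ is a
polynomial ring in one homogeneous element. By the minimality of $\lambda$ it
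equals $\C[f]$. Thus $\C(f)$ is algebraically closed in $\C(X)$, and the
general fiber of $f$ is integral. By homogeneity so is $Y=\{f=1\}$. Since $S$
is a direct summand of $R$, the ring $S/(f-1)$ embeds in $\cO(Y)$. Let $Y_0$
be its spectrum, which has dimension $d-1$.
\par
For $i\ge 0$ set $Q_i=R_{((i-1)\lambda,\,i\lambda]}$. The highest and lowest
weights of a nonzero multiple of $f-1$ differ by at least $\lambda$. Hence
$Q_i$ maps isomorphically onto the image $A_i$ of $R_{\le i\lambda}$ in
$\cO(Y)$. Also $\dim A_i=\dim(R/f)_{\le i\lambda}=O(i^{n-1})$. So
Lemma~\ref{bm} applies to $Y\to Y_0$. We have $\sigma\ge e\lambda^d$, because
$\sum_{i\le m}\dim A_i^0\ge\dim S_{\le m\lambda}$. Note that
$\sum_{i\le m}i\lambda\dim A_i\ge\Xi_{m\lambda}$. For the valuation $w$
attached to a general point $y\in Y$ we therefore obtain
\begin{equation}\label{gain}
\liminf_{m\to\infty}\ c_{m\lambda}\sum_{i=0}^m w(\det A_i)\ \ge\
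(d-1)(e\lambda)^{1/(d-1)}\ >\ d-1.
\end{equation}

\medskip
{\it Step 2. The divisors.} Let $\epsilon$ be rational, with
$0<\epsilon<\min(1,\lambda/4n)$, and let $m$ be a large integer. Set
$$
k=m\lambda,\qquad J=\Big\lfloor\frac k{n+1}\Big\rfloor,\qquad
\beta=\frac{2n\epsilon}\lambda,\qquad
\gamma=(1-\epsilon)c_kG_k\frac{J-1}2 .
$$
Consider the graded subspaces $W_i=\bigoplus_{j=0}^{J-1}f^jQ_i$ of $R$, for
$0\le i\le m$. To any choice of bases $\Sigma_i$ of the $W_i$ we attach
$$
D=\frac{(1-\epsilon)c_k}{J}\sum_{i=0}^m\sum_{s\in\Sigma_i}\dv(s)
+\beta\dv(f)+(1-\gamma-\beta)\dv(f-1).
$$
We have $\beta<\frac12$, and $\gamma\to\frac12(1-\epsilon)$ as $m\to\infty$.
Since $\xi>(i-1)\lambda$ on $W_i$,
$$
\xi(D)\ge(1-\epsilon)c_k(\Xi_k-\lambda G_k)+\beta\lambda
\ \longrightarrow\ (1+\epsilon)n .
$$
Call $(\epsilon,m)$ {\em admissible} if $J\ge 1$, $\gamma+\beta\le 1$, this
lower bound for $\xi(D)$ exceeds $n$, and the conclusion of Lemma~\ref{unif}
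holds for $\epsilon$ and $k$. For fixed $\epsilon$, this is the case for all
large $m$. For an admissible pair, every $D$ is effective and
$o\in LCS(X,B+D)$.
\par
Let $\cN(\epsilon,m)$ be the set of points $y\in Y$ with the following
property: there are complete flags in $W_0,\ldots,W_m$ such that
$y\in LCS(X,B+D)$ for {\em all} bases adapted to these flags. This set is
closed. Indeed, the map from bases to flags is open, so by (F5) the property
defines a closed subset of the product of $Y$ with the flag varieties, and the
flag varieties are complete.

\medskip
{\it Step 3. A general point $y\in Y$ lies in $\cN(\epsilon,m)$ for some
admissible pair.} Let $\tau\in\C$ act on $R_c$ by $\exp(c\tau)$. This
holomorphic flow identifies an analytic neighborhood of $y$ in $X$ with the
product of a disc and a neighborhood of $y$ in $Y$. Let $\rho$ be the
projection to $Y$. For $g\in R_c$ we have $g=f^{c/\lambda}\rho^*(g|_Y)$ near
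$y$.
\par
Take as coordinates on $X$ the function $u_0=f-1$ and the pullbacks by $\rho$
of the coordinates $u_1,\ldots,u_{d-1},u'_1,\ldots,u'_{n-d}$ from the proof of
Lemma~\ref{bm}. For a positive integer $N$, let $v$ be the monomial valuation
with weight $N$ on $u_0$, weight $1$ on $u_1,\ldots,u_{d-1}$, and weight $0$ on
the other coordinates. If $v(D)\ge N+d-1$, then $y\in LCS(X,B+D)$.
\par
Let $g=\sum_cg_c\in Q_i$ and $0\le j<J$. Let $P_{j,c}(t)$ be the Taylor
polynomial of degree less than $J$ of $(t-1)^jt^{-c/\lambda}$ at $t=1$. Then
$$
s_{j,g}:=\sum_cP_{j,c}(f)\,g_c\in W_i,\qquad
s_{j,g}\equiv u_0^j\,\rho^*(g|_Y)\pmod{u_0^J}.
$$
Let $g$ run over a basis of $Q_i\simeq A_i$ adapted to $w$. The congruence
shows that the $s_{j,g}$ form a basis of $W_i$, and that
$v(s_{j,g})\ge\min\{Nj+w(g|_Y),\,NJ\}$. By Lemma~\ref{bm}.1 we have
$w(g|_Y)\le Cm$, where $C$ does not depend on $m$. So the minimum equals its
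first term for at least $J-Cm/N$ values of $j$, and it is always at least
$Nj$. Hence
$$
v(\det W_i)\ge N\binom J2\dim Q_i+\Big(J-\frac{Cm}N\Big)\,w(\det A_i).
$$
Choose complete flags refining the filtrations of the $W_i$ by $v$. For all
bases adapted to them,
$$
v(D)\ge N(1-\beta)+(1-\epsilon)\Big(1-\frac{Cm}{NJ}\Big)\,
c_k\sum_{i=0}^mw(\det A_i).
$$
The ratio $m/J$ tends to $(n+1)/\lambda$. Choose first $N$ large, then
$\epsilon$ small, and finally $m$ large. By (\ref{gain}) the right side
exceeds $N+d-1$, as required.

\medskip
{\it Step 4. Conclusion.} Countably many closed sets $\cN(\epsilon,m)$ cover a
dense open subset of $Y$, so one of them is $Y$ itself. In particular it
contains $z$. Take flags which show this, and choose bases $\Sigma_i$ adapted
both to these flags and to the subspaces $W_i\cap R_{\le c}$. Then
$o,z\in LCS(X,B+D)$.
\par
The top components of $\Sigma_i$ form a homogeneous basis of $W_i$. The
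summands $f^jQ_i$ of $W_i$ have no weight in common. So this basis is the
union, over $j$, of $f^j$ times a homogeneous basis of $Q_i$. It follows that
$$
D^\tp=\frac1J\sum_{j=0}^{J-1}D_j+\dv(f),
$$
where each $D_j$ is $(1-\epsilon)c_k$ times the divisor of a homogeneous basis
of $R_{\le k}=\bigoplus_{i\le m}Q_i$. By Lemma~\ref{unif} the pair
$(X,B+\frac1J\sum D_j)$ is klt, and so $f\in\cI(X,B+D^\tp)$.
\par
Lemma~\ref{top} now gives $h\in\cI(X,B+D)$ with $h^\tp=f$. Since $h(o)=0$, it
has no constant term. Its components of positive weight less than $\lambda$
vanish at $z$, by the choice of $\lambda$. Thus $h(z)=f(z)=1$, which
contradicts $z\in LCS(X,B+D)$.
\end{proof}

\subsection{The minimizer on a ring of invariants}

\begin{thm}\label{local}
Let $(X=\Spec R,B)$ be klt of dimension $n\ge 2$, with $R$ graded by $\N$ and
$B$ homogeneous. Let $S$ be the degree zero part, of dimension $d\ge 1$. Let
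$x\in\Spec S\subseteq X$ be a closed point, with minimizer $\xi$. There is a
number $0<e\le 1$ such that:
\begin{enumerate}
\item $\dim S/\{s\in S;\ \xi(s)>b\}\le(e+\epsilon)b^d/d!+C(n,\epsilon)$ for
all $b\ge 0$ and $\epsilon>0$;
\item $\ord_F(s)\ge e\,\ord_F(\fm_x)\,\xi(s)$ for all nonzero $s\in S$ and all
prime divisors $F$ over $X$ with center $x$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{sd}, $\gr_\xi R$ defines a semistable cone. Since the
valuation ideals of $\xi$ are graded, $\bar S=\gr_\xi S$ is a face of it. As
$S$ is a retract of $R$, we have $\fm_x^k\cap S=(\fm_x\cap S)^k$. By
Theorem~\ref{sd}.1, $\dim\bar S_{\le k}$ therefore grows like $k^d$, and
$\dim\bar S=d$. Let $e$ be the volume of $\bar S$. Then $0<e\le 1$ and part
$1$ hold by Proposition~\ref{count}.
\par
Choose $f_1,\ldots,f_N\in S\cap\fm_x$ whose initial forms generate $\bar S$,
and set $\kappa=\min_i\ord_F(f_i)/\xi(f_i)$. Let $s\in S$ be nonzero. By
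cancelling initial forms repeatedly, we can write $s$ as a linear combination
of monomials in the $f_i$ of value at least $\xi(s)$, plus a remainder on
which $\xi$ is as large as we please. By Theorem~\ref{sd}.1, $\ord_F$ is then
also as large as we please on the remainder. Hence $\ord_F\ge\kappa\xi$ on
$S$.
\par
We obtain a ring homomorphism $\bar S\to\gr_{\ord_F}R$, which sends the class
of $s$ in weight $c$ to its class in degree $\kappa c$. Its kernel is a
homogeneous prime ideal which does not contain every $\ini(f_i)$. So it
vanishes at some point other than the vertex. By Proposition~\ref{weight},
there is $f\in S$ with $0<\xi(f)\le 1/e$ whose initial form is not in the
kernel. Then
$$
\ord_F(\fm_x)\le\ord_F(f)=\kappa\,\xi(f)\le\kappa/e,
$$
which proves $2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degeneration along log canonical centers}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

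\subsection{One center}

\begin{defn}
A {\em germ of rank $j$} is a klt log variety $(X=\Spec R,B)$, with a grading
of $R$ by $\N^j$ and a closed point $x$, such that the associated torus
preserves $B$ and fixes $x$.
\end{defn}

To {\em shrink} a germ means to invert an element of degree zero that does not
vanish at $x$. Every invariant neighborhood of $x$ contains one of this form.
In this chapter, a {\em principal divisor} is a sum
$\Delta=\sum b_i\dv(s_i)$ with $b_i\in\Q_{\ge 0}$ and $s_i\in R\setminus 0$.
Given a valuation, we set $\ini\Delta=\sum b_i\dv(\ini s_i)$. The following
degeneration is familiar when the center is a point (cf. \cite{LX}).

\begin{lem}\label{degen}
Let $(X,B,x)$ be a germ of rank $j$, and let $D$ be an invariant principal
divisor. Assume that $(X,B+D)$ is lc at $x$, with minimal lc center $Z\ne X$.
After shrinking, there is an invariant lc place $E$ of $(X,B+D)$ with center
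$Z$ such that $R'=\gr_{\ord_E}R$ is the ring of a germ $(X',B',x)$ of rank
$j+1$. Here $x\in Z\subset X'$, where $\cO(Z)$ is identified with the part of
$R'$ whose last degree is zero. For any principal divisor $\Delta$ on $X$:
\begin{enumerate}
\item if $(X',B'+\ini\Delta)$ is lc at $x$, then so is $(X,B+\Delta)$;
\item if $(X,B+\Delta)$ is lc at $x$ and $a(E;B+\Delta)=0$, then
$(X',B'+\ini\Delta)$ is lc at $x$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[3.] $\lct_x(X',B')\le\lct_x(X,B)$;
\item[4.] for $0\le i\le j$, the subrings of $R$ and of $R'$ on which the
first $i$ degrees vanish have the same dimension.
\end{enumerate}
\end{lem}

\begin{proof}
Take $D^*$ and $E$ as in (F2). The lc places of $(X,B+D)$ are monomial
valuations on an equivariant log resolution, so $E$ is invariant under the
torus. For small $\epsilon>0$ the pair $(X,B+(1-\epsilon)D^*)$ is klt near
$x$, and $E$ has log discrepancy less than $1$ for it. By
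\cite[Corollary 1.4.3]{BCHM}, $E$ is a divisor on a $\Q$-factorial klt log
variety, projective and crepant over this pair. Relative section rings on such
a model are finitely generated \cite{BCHM}. Hence the algebra
$$
\cR=\bigoplus_{k\in\Z}\{s\in R;\ \ord_E(s)\ge k\}\,t^{-k}
$$
is finitely generated over a neighborhood of $x$. By invariance we may shrink
so that it is finitely generated.
\par
The variety $\cX=\Spec\cR$ is normal, and maps birationally to $X\times\A^1$.
The divisor $X'=\{t=0\}=\Spec R'$ is prime and Cartier, with complement
$X\times\C^*$. For $p,q\ge 0$ consider the valuation
$$
v_{p,q}\Big(\sum s_it^i\Big)=\min_i\,(p\ord_E(s_i)+qi).
$$
Then $\ord_{X'}=v_{1,1}$. Let $\cB$ and $\Delta_\cX$ be the closures of
$B\times\C^*$ and $\Delta\times\C^*$. The pullback to $\cX$ of
$K_{X\times\A^1}+(B+\Delta)\times\A^1+X\times 0$ is
\begin{equation}\label{pull}
K_\cX+\cB+\Delta_\cX+\big(1-a(E;B+\Delta)\big)X'.
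\end{equation}
In particular $K_\cX+\cB$ is $\Q$-Cartier.
\par
Apply (\ref{pull}) to $D^*$, over a neighborhood of $x$. It shows that
$(\cX,\cB+D^*_\cX+X')$ is lc. Since $E$ is the only lc place of $(X,B+D^*)$,
the lc places of this pair are among the $v_{p,q}$. We have
$v_{p,q}(D^*_\cX)=(p-q)\ord_E(D^*)$ and $\ord_E(D^*)>0$. So $X'$ is the only
lc place of $(\cX,\cB+X')$. After shrinking, this pair is plt. By (F3),
$(X',B'=\cB|_{X'})$ is klt.
\par
We have $\Delta_\cX|_{X'}=\ini\Delta$. The closure of $\{x\}\times\C^*$ is a
section of $\cX\to\A^1$ through $x\in X'$. Thus $1$ follows from (F3). So does
$3$, if we apply (F3) to the ideal of this section. Part $2$ follows from
(\ref{pull}) and (F3). For $4$, let $S\subseteq R$ be the subring in question.
The corresponding subring of $\cR$ is a finitely generated domain. It becomes
$S[t,t^{-1}]$ when $t$ is inverted, and its quotient by $t$ is the
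corresponding subring of $R'$.
\end{proof}

\subsection{A chain of centers}\label{chainsec}

Let $(X_0=\Spec R_0,B_0,x)$ be a germ of rank $0$ and positive dimension.
Suppose that to every subvariety $Z\ni x$ of positive dimension we have
attached a finite dimensional space $V(Z)\subset\cO(Z)$, containing a nonzero
function which vanishes at $x$. We will construct germs
$(X_j=\Spec R_j,B_j,x)$ of rank $j$, subvarieties
$X_0=Z_0\supsetneq Z_1\supsetneq\cdots$ through $x$, and rational numbers
$\lambda_j\ge 0$. Up to shrinking, the degree zero part of $R_j$ will be
$\cO(Z_j)$, and $R_{j+1}$ will be $\gr_{\ord_{E_j}}R_j$ for an invariant
divisor $E_j$.
\par
Set $V_i=V(Z_i)\subset R_i$. For a nonzero element $s$, or a subspace $P$, of
$\cO(Z_i)$ and for $j\ge i$, let $s^{(j)}\in R_j$ and $P^{(j)}\subset R_j$ be
obtained by taking initial forms $j-i$ times. By induction, $P^{(j)}$ is
graded, it has the same dimension as $P$, and its nonzero homogeneous elements
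are exactly the $s^{(j)}$ with $s\in P\setminus 0$. A {\em basis divisor} on
$X_j$ is a divisor
$$
\sum_{i<j}\lambda_i\sum_{s\in\Sigma_i}\dv(s),
$$
where each $\Sigma_i$ is a homogeneous basis of $V_i^{(j)}$. We will maintain
the following property, which is trivial for $j=0$:
\begin{itemize}
\item[$(\star_j)$] for every basis divisor $D$ on $X_j$, the pair
$(X_j,B_j+D)$ is lc at $x$, and its minimal lc center at $x$ is contained in
$Z_j$.
\end{itemize}

Assume $(\star_j)$ and $\dim Z_j>0$. Let $D$ run over the basis divisors on
$X_j$, and let $D'=\sum\dv(s)$ run over the divisors of the bases of $V_j$.
Define $\lambda_j$ to be the smallest of the lc thresholds at $x$ of $D'$ with
respect to $(X_j,B_j+D)$. It exists by (F5), and it is finite because some
element of $V_j$ vanishes at $x$. Choose $D$ and $D'$ for which it is
attained, and let $Z_{j+1}$ be the minimal lc center at $x$ of
$(X_j,B_j+D+\lambda_jD')$. By $(\star_j)$ and (F1) it lies in
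$Z_j\cap\Supp D'$, so $Z_{j+1}\subsetneq Z_j$. Applying Lemma~\ref{degen} to
$D+\lambda_jD'$, we obtain $E_j$ and $(X_{j+1},B_{j+1},x)$.

\begin{lem}\label{star}
Let $\Delta=\sum_{i\le j}\lambda_i\sum_{s\in\Sigma_i}\dv(s)$, where the
$\Sigma_i$ are homogeneous bases of the $V_i^{(j)}$ adapted to $\ord_{E_j}$.
Then $a(E_j;B_j+\Delta)=0$. Moreover, $(\star_{j+1})$ holds.
\end{lem}

\begin{proof}
The pair $(X_j,B_j+\Delta)$ is lc at $x$ by the definition of $\lambda_j$.
Since the bases are adapted,
$\ord_{E_j}(\Delta)\ge\ord_{E_j}(D+\lambda_jD')=a(E_j;B_j)$. This proves the
first assertion.
\par
Every basis divisor on $X_{j+1}$ is $\ini\Delta$ for such a $\Delta$, so it
gives an lc pair at $x$ by Lemma~\ref{degen}.2. Let $g\in R_j$ be nonzero with
$\ord_{E_j}(g)>0$. For $\epsilon>0$ the pair $(X_j,B_j+\Delta+\epsilon\dv g)$
is not lc at $x$. By Lemma~\ref{degen}.1 and (F1), $\ini(g)$ vanishes on the
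minimal lc center of $(X_{j+1},B_{j+1}+\ini\Delta)$. These initial forms
generate the ideal of $Z_{j+1}$ in $X_{j+1}$.
\end{proof}

The construction stops at an index $\ell$ with $Z_\ell=\{x\}$. Note that if
$f\in R_0$ and $f|_{Z_i}\ne 0$, then $f^{(i)}=f|_{Z_i}$.

\begin{prop}\label{lift}
For $0\le i<\ell$, let $f_{i\alpha}\in R_0$ be functions whose restrictions to
$Z_i$ are nonzero elements of $V_i$, and such that the $f_{i\alpha}^{(\ell)}$
form a basis of $V_i^{(\ell)}$. Set
$D=\sum_i\lambda_i\sum_\alpha\dv(f_{i\alpha})$. Then $a(x;X_0,B_0+D)=0$.
\end{prop}

\begin{proof}
Let $D^{(j)}$ be the divisor on $X_j$ formed with the $f_{i\alpha}^{(j)}$. By
$(\star_\ell)$, the pair $(X_\ell,B_\ell+D^{(\ell)})$ is lc at $x$, with
minimal lc center $\{x\}$. By Lemma~\ref{degen}.1 every pair
$(X_j,B_j+D^{(j)})$ is lc at $x$. By descending induction on $j$, for
$i\le j<\ell$ the $f_{i\alpha}^{(j)}$ form a homogeneous basis of $V_i^{(j)}$
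adapted to $\ord_{E_j}$. So $E_j$ is an lc place of $(X_j,B_j+D^{(j)})$, by
Lemma~\ref{star}.
\par
Let $g\in R_0$ be nonzero with $g(x)=0$, and suppose that
$(X_0,B_0+D+\epsilon\dv g)$ is lc at $x$ for some rational $\epsilon>0$. An lc
place remains one when the boundary grows and the pair stays lc. Therefore
Lemma~\ref{degen}.2 applies at every step, and
$(X_\ell,B_\ell+D^{(\ell)}+\epsilon\dv g^{(\ell)})$ is lc at $x$. This
contradicts (F1), because $g^{(\ell)}(x)=0$. So by (F1) again, every such $g$
vanishes on the minimal lc center of $(X_0,B_0+D)$ at $x$. This center is
thus $\{x\}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Building singularities}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The optimal bound}

\begin{proof}[Proof of Theorem~\ref{A}]
For $n=1$ we have $\lct_x(X,B)=a(x;X,B)$, and the theorem is the first example
of the Introduction. Let $n\ge 2$. Fix $0<\epsilon<1$, and let
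$C=C(n,\epsilon)$ be the constant of Theorem~\ref{local}.

\medskip
{\it Step 1. The linear systems.} Embed $X$ by a very ample multiple $m_0H$,
and take an affine chart of the projective space which contains $x$. Let
$Z\ni x$ be a subvariety of dimension $d\ge 1$. Let $P_k(Z)$ be the space of
restrictions to $Z$ of the polynomials of degree at most $k$, and let $N_k$ be
its dimension. Then $N_k\sim(H^d\cdot Z)(m_0k)^d/d!$. As $m\to\infty$,
\begin{align*}
m_0\sum_{k=1}^mk(N_k-N_{k-1})&\sim\frac d{d+1}\,m_0mN_m,\\
\sum_{C<\alpha\le N_m}\big(d!\,(\alpha-C)\big)^{1/d}&\sim
\frac d{d+1}\,(H^d\cdot Z)^{1/d}\,m_0mN_m .
\end{align*}
Since $H^d\cdot Z\ge 1$, we can choose $m=m(Z)\ge 1$ such that
\begin{equation}\label{level}
\delta(Z):=m_0\sum_{k=1}^mk(N_k-N_{k-1})\le
(1+\epsilon)\sum_{C<\alpha\le N_m}\big(d!\,(\alpha-C)\big)^{1/d}.
\end{equation}
Set $V(Z)=P_m(Z)$. Run the construction of Section~\ref{chainsec} on a klt
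affine neighborhood of $x$ in this chart, and let $d_i=\dim Z_i$.

\medskip
{\it Step 2. The degree.} Choose a homogeneous basis of $V_i^{(\ell)}$ adapted
to the graded subspaces $P_k(Z_i)^{(\ell)}$. An element of this basis which
lies in $P_k(Z_i)^{(\ell)}$ is of the form $f^{(\ell)}$, for a polynomial $f$
of degree at most $k$ with $f|_{Z_i}\ne 0$. Near $x$, the divisor of $f$ agrees
with a member of $|km_0H|$. So Proposition~\ref{lift} gives an effective
divisor $D\sim_\Q\sum_i\lambda_i\delta(Z_i)H$ on $X$ with $a(x;X,B+D)=0$. Thus
\begin{equation}\label{cost}
\bld_x(B;H)\le\sum_{i<\ell}\lambda_i\delta(Z_i).
\end{equation}

\medskip
{\it Step 3. The minimizer.} Let $\xi$ be the minimizer of $(X_\ell,B_\ell)$
at $x$. Let $S_i\subseteq R_\ell$ be the subring on which the first $i$
degrees vanish. It contains $V_i^{(\ell)}$, and it has dimension $d_i$ by
Lemma~\ref{degen}.4. Apply Theorem~\ref{local} to the grading of $R_\ell$ by
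the sum of the first $i$ degrees, and let $0<e_i\le 1$ be the resulting
number.
\par
We now change the bases. Let $(s_{i\alpha})_\alpha$ be a homogeneous basis of
$V_i^{(\ell)}$ adapted to $\xi$, numbered so that $\xi(s_{i\alpha})$ is
nondecreasing in $\alpha\ge 1$. Set
$$
t_i=\lambda_i\sum_\alpha\xi(s_{i\alpha}).
$$
By Theorem~\ref{local}.1,
$\alpha\le(e_i+\epsilon)\,\xi(s_{i\alpha})^{d_i}/d_i!+C$. Together with
(\ref{level}) and $e_i\le 1$, this gives
\begin{equation}\label{each}
\lambda_i\delta(Z_i)\le(1+\epsilon)(e_i+\epsilon)^{1/d_i}\,t_i\le
(1+\epsilon)\big(e_i^{1/n}+\epsilon^{1/n}\big)\,t_i .
\end{equation}

By $(\star_\ell)$, the pair
$(X_\ell,B_\ell+\sum_{i,\alpha}\lambda_i\dv s_{i\alpha})$ is lc at $x$.
Evaluating $\xi$ on it, we find $\sum t_i\le n$. For a prime divisor $F$ over
$X_\ell$ with center $x$, Theorem~\ref{local}.2 gives
$$
a(F;B_\ell)\ge\sum_{i,\alpha}\lambda_i\ord_F(s_{i\alpha})\ge
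\ord_F(\fm_x)\sum_ie_it_i .
$$
Hence $\sum e_it_i\le\lct_x(X_\ell,B_\ell)\le\lct_x(X,B)$, by
Lemma~\ref{degen}.3.

\medskip
{\it Step 4. Conclusion.} By H\"older's inequality,
$$
\sum e_i^{1/n}t_i\le\Big(\sum t_i\Big)^{1-1/n}\Big(\sum e_it_i\Big)^{1/n}
\le n^{1-1/n}\lct_x(X,B)^{1/n}.
$$
With (\ref{cost}) and (\ref{each}) we obtain
$$
\bld_x(B;H)\le(1+\epsilon)
\big(n^{1-1/n}\lct_x(X,B)^{1/n}+n\epsilon^{1/n}\big).
$$
It remains to let $\epsilon$ tend to $0$.
\end{proof}

\subsection{Global generation}

The passage from singular divisors to sections is the following consequence of
tie breaking and the vanishing theorem.

\begin{prop}\label{kaw}(\cite[Proposition 2.3]{Ka}, \cite[Proposition 5.9]{Am})
Let $(X,B)$ be a projective log variety, $x\notin LCS(X,B)$ a closed point,
and $H$ an ample $\Q$-Cartier divisor. If $L\equiv K_X+B+hH$ is a Cartier
divisor and $h>\bld_x(B;H)$, then $\cI(X,B)\otimes\cO_X(L)$ is generated by
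global sections at $x$.
\end{prop}

Combining it with Theorem~\ref{A}, we obtain:

\begin{cor}\label{free}
In the setting of Theorem~\ref{A}, let $L\equiv K_X+B+hH$ be a Cartier divisor
with
$$
h>n^{1-1/n}\lct_x(X,B)^{1/n}.
$$
Then $L$ has a section which vanishes on $LCS(X,B)$ and does not vanish at
$x$. This holds in particular if $h>n^{1-1/n}a(x;X,B)^{1/n}$, or if $h>n$.
\end{cor}

\begin{rem}
The corollary also holds when $B$ has real coefficients. Choose a rational
$h'<h$ satisfying the same inequality, and a $\Q$-divisor $B'\ge B$ close to
$B$ such that $K_X+B'$ is $\Q$-Cartier. Set $H'=\frac1{h'}(L-K_X-B')$. Then
$H'-H$ is ample, so $H'$ is normalized at $x$, and the corollary applies to
$B'$, $H'$ and $h'$.
\end{rem}

\subsection{The extremal examples}

Fix $n\ge 2$ and $r\ge 1$. The obvious variety with a point of type
$\frac1r(1,\ldots,1)$ is the quotient of $\bP^n$ by the scalar action of
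$\mu_r$ on $\A^n$. It does not serve our purpose, because the images of the
linear subspaces through the origin have too small a degree. We remove these
subvarieties by twisting with a flat bundle. The first half of the next proof
is Mumford's example, as extended by Subramanian \cite{Su}.

\begin{lem}\label{flat}
There are a nonsingular projective curve $P$ and a unitary flat bundle $U$ of
rank $n$ on $P$, with trivial determinant, with the following property. Let
$\bP\to P$ be the bundle of lines in $U$, and let $M=\cO_\bP(1)$. Then
$M^n=0$, and $M^{\dim W}\cdot W\ge r$ for every subvariety $W\subsetneq\bP$
which dominates $P$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a curve of genus $2$. Its fundamental group surjects onto a
free group of rank $2$, so it has a representation with dense image in
$SU(n)$. Let $\bP_\Gamma$ be the bundle of lines in the associated flat bundle.
The curvature form $\omega$ of $\cO(1)$ is locally the pullback of the
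Fubini--Study form of $\bP^{n-1}$. Thus $\omega\ge 0$, $\omega^n=0$, and the
kernel of $\omega$ is the horizontal line field.
\par
Let $W\subset\bP_\Gamma$ be a subvariety of dimension $0<d<n$. If
$\int_W\omega^d=0$, the horizontal field is tangent to $W$ at all nonsingular
points, so $W$ is a union of leaves. This is impossible, since every leaf is
dense. Hence $\cO(1)^d\cdot W\ge 1$.
\par
Let $A_0$ be a very ample line bundle on $\Gamma$, and let $g$ and $g'$ be
general sections of $A_0$ and $A_0^{\otimes r}$. The curves
$P_t=\{s^r=g^r+tg'\}$ in the total space of $A_0$ form a flat family of covers
of $\Gamma$. The general one is nonsingular and connected, and $P_0$ is a union
of $r$ copies of $\Gamma$. Let $P=P_t$ for a very general $t$, and let $U$ be
the pullback of the flat bundle. We may identify $\bP\to P$ with the geometric
generic member of the family $\bP_\Gamma\times_\Gamma P_t\to P_t$. So a
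subvariety $W$ as in the statement specializes to an effective cycle on
$\bP_\Gamma\times_\Gamma P_0$ of the same dimension and degree. By properness
this cycle maps onto $P_0$. It therefore has at least $r$ components, and each
of them has degree at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
{\it Step 1. A hypersurface.} Let $\bar U\to P$ be the $\bP^n$-bundle which
completes the total space of $U$, with divisor at infinity $D_\infty$. The
group $\mu_r$ acts on it by scalars. Let $k\ge n$ be a large integer, and let
$A$ be a divisor of large degree on $P$. Let $Y_0\in|krD_\infty+A|$ be the
invariant hypersurface with equation
$$
a_0+a_1+\cdots+a_k=0,\qquad
a_j\in H^0\big(P,\operatorname{Sym}^{jr}U^*\otimes\cO(A)\big)\mbox{ general}.
$$
These hypersurfaces form a free linear system of ample divisors. So $Y_0$ is
nonsingular, connected, and transversal to $D_\infty$. It meets the zero
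section transversally at points $y=y_1,\ldots,y_N$, which lie over the distinct
zeros $p=p_1,\ldots,p_N$ of $a_0$. Since $k\ge n$, the $a_j$ have no common
zero on $\bP$.
\par
Moreover, the fiber of $Y_0$ over $p$ contains no subvariety through $y$ of
positive dimension and degree less than $r$. Indeed, such subvarieties of
$\bP^n$ form a bounded family. On each of them some linear form $u$ is not
constant, and then $u^r,\ldots,u^{kr}$ are linearly independent on it. So each
imposes at least $k$ conditions on $a_1(p),\ldots,a_k(p)$, and it suffices to
take $k$ larger than the dimension of the family.

\medskip
{\it Step 2. The polarization.} Let $Y$ be the blow-up of $Y_0$ at
$y_2,\ldots,y_N$, let $E$ be the sum of the exceptional divisors, and set
$L=D_\infty-E$. Let $\hat Y$ be the further blow-up at $y$, with exceptional
divisor $E_y$. Projection from the zero section is a morphism
$\phi:\hat Y\to\bP$ with $\phi^*M=L-E_y$. It is finite, since the $a_j$ have no
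common zero. For a subvariety $W\subseteq Y$ of dimension $d>0$, with strict
transform $\hat W$, we have
$$
L^d\cdot W=(\phi^*M)^d\cdot\hat W+\mult_yW .
$$
Hence $L^n=1$. By Lemma~\ref{flat} and the ampleness of $M$ on the fibers,
$L^d\cdot W>0$ for $d<n$ as well. So $L$ is ample. Furthermore,
\begin{equation}\label{deg}
L^d\cdot W\ge r\qquad\mbox{if }y\in W\mbox{ and }0<d<n .
\end{equation}
This follows from Lemma~\ref{flat} if $W$ dominates $P$. Otherwise $W$ lies in
the fiber over $p$, where $L$ is the hyperplane class, and it follows from
Step 1.
\par
The tautological section of $U\otimes\cO(D_\infty)$ gives a section of
$U\otimes\cO_Y(L)$ whose only zero is a simple zero at $y$. By the residue
theorem \cite{GH}, if a section of a vector bundle $\mathcal V$ of rank $n$ on
a compact complex $n$-fold has only simple zeros, then a section of
$K+\det\mathcal V$ which vanishes at all but one of them vanishes at the last
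one too. So every section of $K_Y+nL$ vanishes at $y$.

\medskip
{\it Step 3. The quotient.} Let $\pi:Y\to X=Y/\mu_r$ be the quotient, and let
$x=\pi(y)$. The fixed locus of each nontrivial element of $\mu_r$ consists of
$y$ and the nonsingular divisor $D_\infty+E$. The action on $T_yY\simeq U_p$ is
by scalars. Thus $X$ is nonsingular outside $x$, and $x$ is of type
$\frac1r(1,\ldots,1)$. The blow-up of $\fm_x$ is a log resolution. Its
exceptional divisor is prime and reduced, with log discrepancy $n/r$. This
gives $1$.
\par
Let $\bar D_\infty$ and $\bar E$ be the reduced images of $D_\infty$ and $E$.
They are Cartier, since they avoid $x$. Set
$H_0=\frac1r(\bar D_\infty-\bar E)$, so that $\pi^*H_0=L$. Then $H_0$ is ample
and $H_0^n=1/r$. By (\ref{deg}), $H_0^d\cdot W\ge 1$ for every subvariety
$W\ni x$ of dimension $0<d<n$. So $\lambda H_0$ is normalized at $x$ for
$\lambda\ge r^{1/n}$.
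\par
We have $K_Y\sim(kr-n-1)D_\infty+(n-1)E+K_P+A$. Consider the Cartier divisor
$L'=(k-1)\bar D_\infty-\bar E+K_P+A$ on $X$. Then
$$
\pi^*L'+(r-1)(D_\infty+E)\sim K_Y+nL .
$$
The second term on the left is the ramification divisor of $\pi$, so
$L'\sim_\Q K_X+nH_0$. A section of $L'$ not vanishing at $x$ would give a
section of $K_Y+nL$ not vanishing at $y$. This proves $3$.
\par
Proposition~\ref{kaw} now shows that $\bld_x(0;H_0)\ge n$. On the other hand,
Theorem~\ref{A} gives
$$
\bld_x(0;H_0)=\lambda\,\bld_x(0;\lambda H_0)\le\lambda\,nr^{-1/n}
$$
for every rational $\lambda\ge r^{1/n}$. Hence $\bld_x(0;H_0)=n$, which
completes the proof of $2$.
\end{proof}

\addcontentsline{toc}{section}{\bf References}

\end{document}
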